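# Dynamic Distance Oracles for Planar Graphs with Small Weights in Square-Root Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We present exact distance oracles for undirected planar graphs whose edge weights change over time. For an $n$-vertex graph with weights in $\{1,\dots,W\}$, we give a deterministic oracle that supports weight increases, weight decreases and distance queries in $\tilde O(W\sqrt n)$ worst-case time. The previous bound was $\tilde O(n^{2/3})$, even for weights in $\{1,2\}$, and dates back to 2001. Time $\tilde O(\sqrt n)$ was known only for offline or decrease-only updates. The main tool is a near-linear time algorithm for gluing the distance matrices of two planar pieces when shortest paths may cross the seam any number of times.

## 1 Introduction

A distance oracle stores a graph so that the distance between two vertices can be reported without searching the graph. In many applications, such as road networks, the graph is stable but its edge weights keep changing. An oracle is then judged by its update time and its query time. One can do nothing on an update and run Dijkstra's algorithm on every query, or one can rebuild a static oracle after every update. Either way, one of the two operations takes at least linear time.

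**Distance oracles for planar graphs.** The static problem is now understood up to subpolynomial factors. Charalampopoulos, Gawrychowski, Mozes and Weimann [4] obtained $n^{1+o(1)}$ space with $n^{o(1)}$ query time. Long and Pettie [15] made the query time polylogarithmic, and Mozes and Prigan [16] brought the construction time down to $n^{1+o(1)}$.

The dynamic problem has moved much less. Fakcharoenphol and Rao [8] obtained $\tilde O(n^{2/3})$ time per operation, where $\tilde O$ hides polylogarithmic factors. Later work [11, 12, 13] improved the logarithmic factors and the range of supported updates. Abboud and Dahlgaard [1] proved conditional lower bounds of $n^{1/2-o(1)}$ for polynomially large weights, and of $n^{1/3-o(1)}$ for unweighted graphs under insertions and deletions. Das, Probst Gutenberg and Wulff-Nilsen [7] achieved $\tilde O(\sqrt n)$ when the updates are known in advance, or when weights only decrease. For online updates in both directions, we know of no published exact bound polynomially below $n^{2/3}$, even for weights in $\{1,2\}$.

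The exponent $2/3$ has a simple source. The graph is divided into pieces with $r$ vertices and $O(\sqrt r)$ boundary vertices. A query scans all $O(n/\sqrt r)$ boundary vertices. An update recomputes the $\sqrt r\times\sqrt r$ distance matrix of one piece. To reach $\sqrt n$, one would like to recompute this matrix in time proportional to its *dimension*.

**Our results and techniques.** We consider a fixed undirected planar graph. An update sets the weight of an edge to any value in $\{1,\dots,W\}$. After $\tilde O(nW)$ preprocessing, we obtain either of the following deterministic worst-case $\langle$update, query$\rangle$ times (see Theorem 9 and Corollary 10):

1. $\langle \tilde O(W\sqrt n),\ \tilde O(W\sqrt n)\rangle$;
2. $\langle \tilde O(W^2\sqrt n),\ \tilde O(\sqrt n)\rangle$.

This is $\tilde O(\sqrt n)$ for polylogarithmic weights, and it improves on $n^{2/3}$ whenever $W\le n^{1/6-\epsilon}$. We do not settle the dynamic problem in full. Directed graphs, large weights, and unrestricted edge insertions and deletions are not covered.

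**Stitching.** With small weights, the distances along a short boundary have a description of near-linear size. Abboud, Gawrychowski, Mozes and Weimann [2] used this *unit-Monge* property to compress planar metrics. Tiskin [17] showed how to multiply unit-Monge matrices in near-linear time, and Charalampopoulos, Kociumaka and Mozes [5] used his algorithm to maintain distances in acyclic alignment grids. The authors of [2] remarked that they were unable to exploit fast multiplication in general planar graphs. A product accounts for paths that cross a separator once, whereas a shortest path may cross it many times.

Our first ingredient removes this obstacle. We replace everything outside the seam by a virtual planar piece whose size depends only on the seam. This lets us close the seam by divide and conquer, with two products per recursive call (Section 3). An oracle for graphs of small radius follows (Section 4).

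A general planar graph can be cut into clusters of small radius, but a cluster may have many holes, and long faces destroy the unit-Monge property. Our second ingredient is a decomposition that leaves two holes per cluster and hides the others inside short cycles. A shortest path between two vertices of a short cycle stays near the cycle, so the hidden parts can be truncated (Section 5).

## 2 Preliminaries

The input graph $G$ is simple, connected and embedded in the plane, and $W\le\sqrt n$. We double all weights, so that all distances are even. A *corner* of a face is an occurrence of a vertex on its facial walk. Every edge has two *sides*.

**Monge matrices.** The *density* of a matrix $A$ at $(i,j)$ is
$$A[i,j+1]+A[i+1,j]-A[i,j]-A[i+1,j+1].$$
The matrix is *Monge* if all densities are nonnegative. Its *core* is the list of nonzero densities, and $\delta(A)$ is their number. The *condensed representation* consists of the first row, the first column and the core.

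**Observation 1.** Let $A$ be a $p\times q$ Monge matrix. Its condensed representation can be preprocessed in near-linear time to return any entry in $\tilde O(1)$ time. Conversely, this representation can be computed by evaluating $\tilde O(p+q+\delta(A))$ entries.

For the first claim, use two-dimensional prefix sums over the core. For the second, note that four entries give the total density of a rectangle, and keep halving the rectangles of positive total.

**Theorem 2** ([10])**.** Let $A$ and $B$ be Monge matrices of sizes $p\times q$ and $q\times r$. Their min-plus product is Monge and has core size at most $2(\delta(A)+\delta(B))$. Its condensed representation can be computed from those of $A$ and $B$ in $\tilde O(p+q+r+\delta(A)+\delta(B))$ time.

**FR-Dijkstra.** A *Monge family* is a collection of nonnegative Monge matrices whose entries can be evaluated in $\tilde O(1)$ time, and whose rows and columns are labeled by vertices. It defines an undirected graph with one edge per entry. Its *dimension* is the total number of rows and columns.

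**Theorem 3** ([8, 12])**.** A shortest path tree in the graph of a Monge family of dimension $N$ can be computed in $\tilde O(N)$ time.

A function $P(x,y)$ on the pairs $x<y$ of an ordered set is *triangular* if
$$P(x,y)+P(x',y')\ge P(x,y')+P(x',y)\qquad\text{for } x<x'<y<y'.$$
Recursively halving the set and reversing columns turns a nonnegative triangular function on $p$ elements into a Monge family of dimension $O(p\log p)$. A restriction of a triangular function is triangular.

**Disks and chords.** A *disk* is a connected weighted plane graph with a cyclic list of *ports*. These are vertices of the outer face, listed in facial order, possibly with repetitions. A *gap* is a pair of consecutive ports, and its length is their distance. An *arc* is a sequence of consecutive ports, and its length is the sum of the lengths of its gaps.

Two distinct gaps $(a,a')$ and $(b,b')$, both written in cyclic order, define a *chord* of weight
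$$\tfrac12\big(d(a,b)+d(a',b')-d(a,b')-d(a',b)\big).$$
The weight is nonnegative, because an $a$-to-$b$ path meets every $a'$-to-$b'$ path. By telescoping, $d(x,y)$ is the total weight of the chords that separate the ports $x$ and $y$ (cf. [6]). In particular, the weights of the chords at a gap sum to its length.

Conversely, every system of weighted chords comes from a disk. Draw the chords as straight segments in general position, and take the adjacency graph of the resulting regions. Crossing a chord costs its weight. A straight walk between two boundary regions crosses exactly the chords that separate them.

A disk is *integral* if its chord weights are integers. Equivalently, its port distances are integers and its ports can be 2-colored so that a distance is even exactly when the two colors agree. Identifying ports of equal color preserves this property. Disks made from parts of $G$ are integral with a single color.

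**Summaries.** Suppose the ports are partitioned into $O(1)$ arcs, some of which are declared *short*. A *summary* of the disk returns $d(x,y)$ in $\tilde O(1)$ time whenever $x$ is in a short arc.

**Lemma 4.** Consider an integral disk with $p$ ports whose short arcs have total length $\lambda$. A summary can be built using $\tilde O(p+\lambda)$ time and evaluations of the distances it must return. These distances form a Monge family of dimension $\tilde O(p)$.

*Proof.* At most $\lambda$ chords of positive weight have an end in a short arc. The distances between two different arcs form a Monge matrix once one arc is reversed. Its densities are twice the chord weights, so Observation 1 applies if one of the arcs is short.

Within a short arc $X$, the distance function is triangular. We find the chords with both ends in $X$ by recursively halving $X$ and applying Observation 1. Then $d(x,y)$ is the length of the subarc from $x$ to $y$, minus twice the weight of the chords with both ends in that subarc. This is a two-dimensional range sum. ∎

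**Low-diameter decompositions.** We use the standard ball-growing lemma.

**Lemma 5** ([3])**.** Given a graph with $m$ edges and an integer $D\ge1$, one can partition its vertices in linear time into clusters with at most $m/D$ edges between clusters. Each cluster induces a connected subgraph whose radius, measured in edges, is $O(D\log m)$.

## 3 Stitching disks in near-linear time

Let $a_1,\dots,a_m$ and $b_1,\dots,b_m$ be two arcs of short ports, where $a_i$ and $b_i$ have the same color. We assume one of the following:

- the arcs belong to one integral disk, in which $a_m,\dots,a_1,b_1,\dots,b_m$ are consecutive ports;
- the arcs belong to two different integral disks and have opposite orientations.

*Stitching* identifies $a_i$ with $b_i$ for every $i$. The result is an integral disk whose ports are the remaining ports. A stitched vertex that should stay a port is listed an extra time beforehand. The gap between $a_1$ and $b_1$ may be arbitrarily long.

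Let $d$ and $d'$ be the distances before and after stitching, with $d=\infty$ between different disks.

**Lemma 6.** Suppose we have summaries of the disks, there are $p$ ports in total, and the two arcs have total length $\lambda$. In $\tilde O(p+\lambda)$ time we can compute a triangular function $P$ on the remaining ports, evaluable in $\tilde O(1)$ time, such that for all $x<y$:

1. $P(x,y)\ge d'(x,y)$;
2. $P(x,y)$ is at most the length of any $x$-to-$y$ path in the new disk that visits a stitched vertex.

In particular $d'=\min(d,P)$, so Lemma 4 yields a summary of the new disk.

*Proof.* First identify only $a_1$ with $b_1$. The new distance between $x$ and $y$ is
$$\min\{d(x,y),\ d(x,a_1)+d(b_1,y),\ d(x,b_1)+d(a_1,y)\},$$
which we can evaluate when $x$ is short. From now on $d$ denotes this distance. We have a single disk, in which the two arcs form one arc $U=(u_0,\dots,u_k)$ of length at most $\lambda$. It remains to identify each $u_i$ with $u_{k-i}$. Order the remaining ports starting from the one next to $u_0$.

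*Three kinds of chords.* Call a chord *inner*, *outgoing* or *outer* if it has two, one or zero ends in gaps of $U$. Let $A_i$ be the total weight of the outgoing chords with an end between $u_0$ and $u_i$. Let $h_i$ be the total weight of the inner chords that separate $u_i$ from $u_0$. These numbers can be computed from
$$d(u_0,u_i)=A_i+h_i,\qquad d(u_i,u_k)=A_k-A_i+h_i,\qquad d(u_0,u_k)=A_k .$$

For a remaining port $x$, let $F(x,i)=d(x,u_i)-h_i$. This is the weight of the non-inner chords that separate $x$ from $u_i$. The matrix $F$ is Monge and has core size at most $\lambda$. It satisfies
$$F(x,i)+|A_i-A_j|\ \ge\ F(x,j), \tag{1}$$
$$F(x,i)+F(y,j)-(A_i-A_j)\ \ge\ d(x,y)\qquad\text{for } x<y,\ j\le i. \tag{2}$$

Inequality (1) holds because the only non-inner chords that separate $u_i$ from $u_j$ are the outgoing chords with an end between them.

For (2), we count each chord separately. Consider an outgoing chord with an end between $u_j$ and $u_i$. The remaining ports on the side of $u_j$ form a prefix of the order. Hence the chord is counted on the left-hand side with net multiplicity one if it separates $x$ from $y$, and zero otherwise. Any other non-inner chord has $u_i$ and $u_j$ on the same side. If it separates $x$ from $y$, it is counted in one of the two $F$ terms. Inner chords do not separate $x$ from $y$.

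*The virtual disk.* Define a disk $N$ with ports $u_0,\dots,u_k,c_k,\dots,c_0$. Its chords are the inner chords, together with a chord of weight $A_i-A_{i-1}$ from the gap $(u_{i-1},u_i)$ to the gap $(c_i,c_{i-1})$ for each $i$. In other words, the outgoing chords are straightened to run in parallel. The disk $N$ is integral, its gaps have total length at most $2\lambda$, and
$$d_N(u_i,u_j)=d(u_i,u_j),\qquad d_N(c_i,u_j)=|A_i-A_j|+h_j,\qquad d_N(c_i,c_j)=|A_i-A_j|.$$

Let $Z(i,j)$ be the distance between $c_i$ and $c_j$ after stitching $U$ in $N$. Let $\kappa(a,b)$ be the distance between $u_a$ and $u_b$ after stitching. It is the same in $N$ and in the original disk, since it depends only on the distances within $U$.

We claim that, for $x<y$, the function
$$P_0(x,y)=\min_{i,j}\ F(x,i)+Z(i,j)+F(y,j)$$
has properties 1 and 2.

A path that visits a stitched vertex has length at least $d(x,u_a)+\kappa(a,b)+d(u_b,y)$ for some $a,b$. Since $Z(a,b)\le h_a+\kappa(a,b)+h_b$, property 2 follows.

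For property 1, consider a path of length $Z(i,j)$. If it uses no identification, then $Z(i,j)=|A_i-A_j|$. By (1) and (2), the corresponding term is at least $F(x,j)+F(y,j)\ge d(x,y)$. Otherwise
$$Z(i,j)=d_N(c_i,u_a)+\kappa(a,b)+d_N(u_b,c_j)$$
for some $a,b$. By (1), the term is then at least $d(x,u_a)+\kappa(a,b)+d(u_b,y)\ge d'(x,y)$.

*Making the middle factor Monge.* Since $F$ is Monge and $Z$ is symmetric, for $x<y$ the minimum in $P_0$ is attained with $i\le j$. Let $B_i=\sum_{l\le i}Z(l-1,l)$, and define
$$\tilde Z(i,j)=\begin{cases}Z(i,j)& i\le j,\\ B_j-B_i & i>j,\end{cases}\qquad P(x,y)=\min_{i,j}\ F(x,i)+\tilde Z(i,j)+F(y,j).$$
Thus $P\le P_0$ for $x<y$. As $Z(l-1,l)\le A_l-A_{l-1}$, inequality (2) shows that every term with $i>j$ is at least $d(x,y)$. So $P$ also has properties 1 and 2.

With its columns reversed, $\tilde Z$ is Monge. Indeed, the density of the $2\times2$ block on rows $i,i+1$ and columns $j,j+1$ is zero if $j\le i$. If $j>i$, it is twice the weight of a chord of the stitched $N$. The core therefore has size at most $\lambda$.

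Hence $P$, with its columns reversed, is the product of three Monge matrices: $F$, the column-reversed $\tilde Z$, and $F^{\mathsf T}$ with both rows and columns reversed. It follows that $P$ is triangular. Given a summary of the stitched $N$, Observation 1 and Theorem 2 compute it in $\tilde O(p+\lambda)$ time.

*The recursion.* It remains to stitch $N$, all of whose $O(m)$ ports we declare short. If $m\le2$, we use brute force. Otherwise we split the $m-1$ gaps of each arc into two halves. We stitch the first halves by applying the lemma recursively and build a summary of the result. Then we do the same for the second halves.

Stitching never lengthens a gap of these arcs, so the two recursive calls have arc lengths $\lambda_1+\lambda_2\le\lambda$. Apart from these calls, we spend $\tilde O(m+\lambda)$ time. A call on a smaller arc builds its own smaller virtual disk. Thus each of the $O(\log m)$ levels of the recursion costs $\tilde O(m+\lambda)$. ∎

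## 4 An oracle for graphs of small radius

We describe this oracle in the more general form needed in Section 5.

A *frame* is a connected plane graph $C$, with at least one edge, together with a spanning tree $T$ whose paths have at most $\rho$ edges. Its faces are of three kinds.

- One or two faces are *holes*. Some $\tau$ of their corners are *terminals*.
- A face may be *filled*, provided that its facial walk consists of at most two non-tree edges and at most two paths of $T$. It then contains a disk bounded by a cycle with one vertex per corner of the face. We are given only a summary of this disk, in which all these vertices are short ports.
- All other faces are *empty*.

Let $\hat C$ be $C$ together with the contents of its filled faces. A Monge family *represents* a set of vertices of $\hat C$ if two conditions hold. No entry is smaller than the distance in $\hat C$ between its labels, and the graph of the family preserves all distances within the set.

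**Lemma 7.** A frame can be preprocessed in $\tilde O(|C|W)$ time. After a change to one edge weight or one given summary, the data structure can be repaired in $\tilde O(\rho W+\tau)$ time. It provides:

(a) a Monge family of dimension $\tilde O(\tau)$ that represents the terminals;

(b) for any $O(1)$ requested vertices of $C$ and filled faces, a Monge family of dimension $\tilde O(\rho+\tau)$ that represents the terminals, the requested vertices and the vertices of the requested faces;

(c) a summary of $\hat C$ in which all terminals are short ports, if there is just one hole and it has $O(\rho)$ edges.

The rest of this section proves the lemma. The decomposition is the usual one by fundamental cycles [14].

**Tiles.** In each face that is not filled, add a *center* and join it to every corner by a *spoke*. Add one spoke of each center to $T$, obtaining a tree $T^+$. Centers and spokes only guide the decomposition, and are never used by paths.

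Cutting the sphere along $T^+$ gives a polygon whose sides, in order, form the Euler tour of $T^+$. The other spokes and the non-tree edges are diagonals of this polygon. They divide it into *tiles*, namely triangles and filled faces. We assign each terminal to one triangle at its corner.

The adjacency graph of the tiles is a tree of maximum degree three. We split it recursively, one diagonal at a time, alternately balancing the number of tiles and the number of bounding diagonals (cf. [9]). This gives a binary hierarchy of depth $O(\log n)$. Each node $Q$ is a subpolygon bounded by $O(1)$ diagonals.

**The disk of a node.** A *run* of $Q$ is a maximal interval of the Euler tour that consists of sides of $Q$ and does not pass through the center of a hole. There are $O(1)$ runs. We *fold* each run by gluing the two sides of every edge that occurs twice in it, except for the tree spoke of a hole.

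These pairs of sides are nested like parentheses, so $Q$ remains a topological disk. Apart from spokes, what is left of each run is a path of $T$. Let $H_Q$ be the graph drawn in this topological disk, without centers and spokes. It is connected, since adjacent tiles share a vertex of $C$.

The short ports of $H_Q$ are its vertices on the boundary of the topological disk. They form $O(1)$ arcs of total length $O(\rho W)$. The other ports are the terminals assigned to triangles of $Q$. If $Q$ has such a triangle, the center of that hole lies on the boundary of $Q$. Deleting the center therefore puts these terminals on the outer face, where they form one arc.

**The data structure.** Each node stores a summary of $H_Q$. For a leaf, the summary is trivial or given. Let $Q$ have children $Q_1,Q_2$ that share a diagonal $ab$. We obtain $Q$ by gluing along $ab$ and then folding at $a$ and at $b$, where runs are concatenated. This takes at most two stitches.

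- Suppose $ab$ is an edge of $C$. The first stitch starts at $b$, passes $a$, and follows the sides folded at $a$. The second follows the sides folded at $b$.
- Suppose $ab$ is a spoke with center $b$. The first stitch starts at $a$ and follows the sides folded at $a$. Folding occurs at $b$ only if the face is empty and both sides of its tree spoke are in $Q$. In that case, the second stitch starts at the two copies of the other endpoint of that tree spoke, which are consecutive ports.

No other spoke is folded in a merge. Such a fold would require a run that covers the whole tour, and so passes through the center of a hole.

Every short port of $H_Q$ is a short port of a child. Lemmas 4 and 6 thus compute the summary of $H_Q$ in $\tilde O(\rho W+\tau)$ time. We also keep the function $P$ of each stitch, restricted to the terminals. Let $\mathcal P$ be the collection of these functions. Every terminal is in $O(\log n)$ nodes, so $\mathcal P$ has dimension $\tilde O(\tau)$.

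An update changes $O(1)$ leaves, and we recompute their ancestors. For the construction time, note that the nodes at one depth have $O(|C|)$ ports in total, and that their short arcs have total length $O(|C|W)$.

**Query.** We first note the following property.

> $(*)$ For terminals $x\neq y$ of a node $Q$, some function of $\mathcal P$ has a value at $(x,y)$ of at most $d_{H_Q}(x,y)$.

If a shortest path visits a vertex stitched at $Q$, apply Lemma 6 to the last such stitch. Otherwise the path lies in one child, and we use induction. At a leaf there are at most two terminals, and we simply add their distance to $\mathcal P$. All values in $\mathcal P$ are upper bounds on distances in $\hat C$, because every path in $H_Q$ maps to a walk in $\hat C$.

If there is one hole, the graph at the root is $\hat C$, and $(*)$ gives (a). For (c), we also declare the terminals short in every node. Their arcs have length $O(\rho W)$, so the bounds are unchanged.

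For (b), choose a tile for each request. These tiles, together with the siblings hanging off their root paths, partition the polygon into $O(\log n)$ nodes. Return $\mathcal P$ and the families that Lemma 4 gives for these nodes.

To see that this suffices, call a vertex *shared* if it has a copy on the boundary of one of these nodes. Then all its copies are on such boundaries. Every requested vertex and every vertex of a requested face is shared. Split a shortest path at its shared vertices. Each part lifts to a single $H_Q$, and each end of the part is a short port or a terminal of $Q$. The part is covered by the summary of $Q$ if one end is short, and by $(*)$ otherwise.

**Dealing with two holes.** It remains to prove (a) for two holes, with terminal sets $X$ and $Y$. The graph $K$ at the root is $\hat C$ cut along the path $S$ of $T$ that joins the two tree spokes. Its ports appear in the cyclic order $X,S^+,Y,S^-$, where $S^+$ and $S^-$ are the two copies of $S$. Paths that avoid $S$ are covered by $(*)$.

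For pairs within $X$, drop the ports of $Y$ and stitch $S^+$ to $S^-$. The resulting function $P$ covers all paths that visit $S$. Pairs within $Y$ are symmetric.

For pairs in $X\times Y$, we pass to the cyclic cover. Take copies $K^i$ of $K$ for all integers $i$, and identify $S^-$ in $K^i$ with $S^+$ in $K^{i+1}$. This is an infinite strip, with the copies of $X$ on its top boundary and those of $Y$ on its bottom boundary. A path from $x\in X$ to $y\in Y$ lifts to a path from $x^0$ to some $y^\omega$. We call $\omega$ its *winding number*.

Let $f$ and $g$ be the top and bottom endpoints of $S$, and let $f^i,g^i$ be their copies in $S^+$ of $K^i$. Compute a shortest $f$-to-$g$ path $\pi$ in $\hat C$. For this, apply Theorem 3 to the short ports of $K$, with zero-length edges between corresponding ports of $S^+$ and $S^-$. The net number of these edges on the path gives the integer $\omega_0$ for which $\pi$ lifts to a path from $f^0$ to $g^{\omega_0}$.

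We claim that some shortest $x$-to-$y$ path has winding number $\omega$ with $|\omega-\omega_0|\le1$. Since $\pi$ is a shortest path, we can choose an $x$-to-$y$ shortest path whose intersection with $\pi$ is empty or a common subpath. The lifts of $\pi$ are disjoint, so the lifted path meets at most one of them.

On the other hand, $x^0$ lies between $f^0$ and $f^1$, and $y^\omega$ lies between $g^\omega$ and $g^{\omega+1}$. By planarity, the lifted path meets the lift of $\pi$ from $f^i$ to $g^{i+\omega_0}$ whenever
$$1\le i\le\omega-\omega_0\qquad\text{or}\qquad \omega-\omega_0+1\le i\le0 .$$
This proves the claim.

A simple path changes copies only at distinct vertices of $S$. Its lift therefore stays within the copies $K^i$ with $|i|\le|S|+3$. For each of the three values of $\omega$, we assemble this finite chain, keeping only $X^0$ and $Y^\omega$ as terminals.

The chain consists of at most five blocks: $K^0$, $K^\omega$, and up to three chains without terminals. A summary of a chain without terminals is obtained by repeated doubling, with $O(\log n)$ stitches. We stitch the blocks together and add the resulting functions $P$, restricted to the terminals, to $\mathcal P$.

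If a lifted shortest path visits a seam between blocks, it is covered by the last such stitch. Otherwise it lies in $K^0$ and is covered by $(*)$. Paths in the strip project to walks in $\hat C$, so no distance is underestimated.

This computation takes $\tilde O(|S|W+\tau)$ time and adds $\tilde O(\tau)$ to the dimension. We repeat it after every update. Lemma 7 follows. ∎

Taking any face as a hole with no terminals, and requesting the two query vertices, we obtain the following.

**Theorem 8.** An undirected planar graph of radius $\rho$, measured in edges, with weights in $\{1,\dots,W\}$, has an exact distance oracle with update time $\tilde O(\rho W)$ and query time $\tilde O(\rho)$.

## 5 An oracle for general planar graphs

Fix an integer $D$ with $1\le D\le n$. The decomposition below depends only on the embedded graph and on $W$, so it never changes.

An *instance* is a connected plane graph whose vertices and edges are copies of those of $G$. Its *size* is the number of its edge sides that do not face the outer face. The top instance is $G$. Every other instance will be bounded by a simple cycle with at most $L=O(D\log n)$ edges.

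**Pockets.** Given an instance $I$, apply Lemma 5 to it. Let $C$ be the subgraph induced by a cluster, and let $T$ be a BFS tree of $C$ from its center. The non-tree edges form a spanning tree $T^*$ of the faces of $C$.

Give the outer face $R$ of $C$ weight zero. Give every other face of $C$ a weight equal to the number of edge sides of $I$ that lie in it. Let $R'$ be a weighted centroid of $T^*$, possibly equal to $R$. We call each component of $T^*-\{R,R'\}$ a *pocket*. Its weight is at most half the size of $I$.

At most two edges of $T^*$ leave a pocket. Hence, when the sphere is cut along $T$, the pocket is a subpolygon with at most two diagonals and two runs. Folding its runs yields a topological disk bounded by at most two non-tree edges and two paths of $T$. We choose $L$ to bound the number of these edges. This disk, with everything of $I$ drawn in it, is an instance of at most half the size of $I$. We identify the pocket with this instance.

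Delete from $C$ all vertices and edges in the interiors of these disks. The deleted tree edges form pendant subtrees, so what remains of $T$ is a spanning tree of what remains of $C$. We obtain a frame with $\rho=O(L)$. Its holes are $R$ and $R'$, and its filled faces are the pockets. The graph $\hat C$ is the cluster together with the contents of its pockets.

Call a cluster *live* if it does not lie in a pocket of another cluster. Every other cluster lies in a pocket of a live one. Of two live clusters, each lies in a hole of the other. Therefore the pockets of live clusters have disjoint interiors, and the graphs $\hat C$ of the live clusters partition the vertices of $I$.

The edges of $I$ outside these graphs are called *links*. A link joins two live clusters and lies in a hole of each. We make a terminal of every corner at which a link is attached.

If $I$ is not the top instance, every vertex on its boundary cycle lies on the outer face of a live cluster, and we make it a terminal too. Altogether, the frames of $I$ have $O(n/D+L)$ terminals. A live cluster with a single vertex needs no frame.

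We recurse on the pockets of live clusters. The recursion has depth $O(\log n)$. At each level, every edge side of $G$ is counted in the size of at most one instance. Every edge of a pocket has a side that is counted in its size. So every edge of $G$ has $O(1)$ copies per level.

**Collars.** To use Lemma 7 for a cluster, we need a summary of each of its pockets $J$. Any two boundary vertices of $J$ are joined along the boundary by at most $L$ edges. The ratio between any two weights is at most $W$, so a shortest path between them has at most $LW$ edges.

Define the *collar* of $J$ to be the subgraph induced by the vertices within $LW$ edges of its boundary. Under every allowed weight assignment, the collar has the same boundary-to-boundary distances as $J$.

With a BFS tree rooted on the boundary, the collar is a frame with $\rho=O(LW)$. Its outer face is the only hole, all corners of that face are terminals, and all other faces are empty. Lemma 7(c) then provides the summary of $J$.

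**The data structure.** For every instance, we store its links and the structure of Lemma 7 for each of its live clusters. For every instance other than $G$, we also store the structure of Lemma 7 for its collar.

**Query.** To find the distance between $s$ and $t$, we follow each of them down the recursion, starting at the top instance.

Suppose that $s$ has been followed into $I$, and that it belongs to $\hat C$. If $s$ is a vertex of the frame, we request $s$ from that frame and stop. If its cluster is a single vertex, there is nothing to request. Otherwise $s$ lies in the interior of a pocket. We request that filled face and follow $s$ into the pocket.

We do the same for $t$, and call the $O(\log n)$ instances visited *active*. The *query graph* consists of the following, for every active instance:

- its links, as $1\times1$ matrices;
- the family of Lemma 7(a) for each live cluster;
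- the family of Lemma 7(b) for each live cluster that received a request.

All rows and columns are labeled by the corresponding vertices of $G$. We run FR-Dijkstra from $s$ and return the distance found to $t$.

**Query correctness.** No edge of the query graph is shorter than the distance in $G$ between its endpoints, so the answer is never too small.

For the converse, call a vertex of an active instance $I$ *special* if it is a copy of $s$ or $t$ that was followed into $I$, or if $I$ is a pocket and the vertex is on its boundary. We show, from the deepest instances upwards, that the query graph connects any two special vertices $x,y$ of $I$ by a path of length at most $d_I(x,y)$.

Take a shortest $x$-to-$y$ path in $I$. Suppose that $x$ is in the interior of a pocket $J$. Then $J$ is active and $x$ is special in $J$. If the path never reaches the boundary of $J$, then $y$ is also special in $J$, and induction applies. Otherwise, induction applies to the prefix that ends at the first boundary vertex of $J$, and we remove this prefix. We treat $y$ in the same way.

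Each end of the remaining path is now a terminal, a requested vertex, a vertex of a requested face, or a single-vertex cluster. Remove the links from this path. Every nontrivial subpath that is left lies in one graph $\hat C$ and joins two vertices represented by its family. This completes the induction. For $I=G$, it shows that the answer is exact.

**Query time.** Each active instance contributes dimension $\tilde O(n/D+L)$. By Theorem 3, a query takes $\tilde O(n/D+D)$ time.

**Update time.** The changed edge has $O(\log n)$ copies. We first repair every collar that contains a copy, in $\tilde O(LW^2)$ time each. We then repair every cluster frame in which an edge weight or a pocket summary has changed, in $\tilde O(LW+n/D)$ time each. There are $O(\log n)$ such repairs. They do not propagate further, because the summary of a pocket is computed from its collar alone. The total is $\tilde O(DW^2+n/D)$.

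**Space and construction time.** At each level of the recursion, the frames and collars have $O(n)$ edges in total. The decomposition takes near-linear time, and Lemma 7 builds all the structures in $\tilde O(nW)$ time. The same bound on the space holds for every weight assignment.

We have proved our main result.

**Theorem 9.** Let $G$ be an undirected planar graph with $n$ vertices and weights in $\{1,\dots,W\}$, and let $1\le D\le n$. There is a deterministic data structure, with $\tilde O(nW)$ size and construction time, that supports:

- setting the weight of an edge to any value in $\{1,\dots,W\}$, in $\tilde O(DW^2+n/D)$ worst-case time;
- reporting the exact distance between two vertices, in $\tilde O(D+n/D)$ worst-case time.

**Corollary 10.** The following bounds are achievable.

(a) Updates and queries in $\tilde O(W\sqrt n)$ time.

(b) Updates in $\tilde O(W^2\sqrt n)$ time and queries in $\tilde O(\sqrt n)$ time.

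(c) Deletions and reinsertions of edges of an unweighted planar graph, and distance queries, in $\tilde O(W\sqrt n)$ time, provided that the endpoints of every deleted edge always remain within distance $W$.

*Proof.* For (a), take $D=\lceil\sqrt n/W\rceil$. For (b), take $D=\lceil\sqrt n\rceil$. For (c), give each deleted edge weight $W$, which does not change any distance, and apply (a). ∎

## 6 Final remarks

The main remaining question is whether $\tilde O(\sqrt n)$ time per operation is possible for arbitrary weights, which would match the lower bound of [1]. Our use of small weights is twofold. They keep the cores small in Lemma 6, and they confine shortest paths to the collars. Unrestricted deletions interfere with both, since they can destroy the short cycles on which the decomposition rests. It is also open whether $\sqrt n$ is the right bound for small weights, as the $n^{1/2-o(1)}$ lower bound relies on polynomially large ones.
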